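\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ball}{\mathbb B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\red}{red}

\begin{document}
\title[Sampling and counting in a weak random field]{Sampling and counting in the ordered phase of the random field Ising and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
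Let $d\ge3$ and $q\ge2$. We give polynomial-time algorithms that sample from the $q$-state random field Potts model on a box in $\Z^d$ and approximate its partition function, at low temperature and weak disorder, with monochromatic boundary conditions. They succeed with high probability over the field. Earlier polynomial-time algorithms for the random field Ising model on $\Z^d$ need the influence of the boundary to decay, which it does not in this regime. For $q\ge3$ the worst-case problem is NP-hard.

The starting point is the algorithmic treatment of unstable ground states due to Borgs, Chayes, Helmuth, Perkins and Tetali. A random field makes every ground state unstable somewhere, and the resulting contours can be too large to list. We show that they behave like minimal surfaces, so that their cross-sections can be listed, and we assemble the contours from these cross-sections by recursive rejection sampling.
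\end{abstract}
\maketitle

\section{Introduction}

The random field Potts model is a distribution on colorings of a lattice in which neighbors prefer to agree and each vertex has its own random preferences. Take the colors to be $\Z_q$. For finite $V\subset\Z^d$, let $\Omega_V$ be the set of $\sigma\colon\Z^d\to\Z_q$ that vanish outside $V$, and let $H(\sigma)$ count the bichromatic edges of $\sigma$. A \emph{field} is a family of functions $h_v\colon\Z_q\to\mathbb R$. Writing $h(\sigma)=\sum_v(h_v(\sigma_v)-h_v(0))$, the model at inverse temperature $\beta$ is given by
\[
w(\sigma)=e^{-\beta H(\sigma)+\beta h(\sigma)},\qquad Z_V=\sum_{\sigma\in\Omega_V}w(\sigma),\qquad \mu_V(\sigma)=\frac{w(\sigma)}{Z_V}.
\]
For $q=2$ this is the random field Ising model with plus boundary conditions.

Put $|h_v|=\max_a|h_v(a)|$. A random field is \emph{$\eps$-weak} if the $h_v$ are independent, each $h_v(\cdot+1)$ has the same law as $h_v$, and $\E\exp(|h_v|^2/\eps^2)\le2$. Independent centered Gaussians of a common small variance are an example. So are small symmetric two-valued Ising fields.

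We consider the two usual computational problems. An \emph{efficient sampling scheme} takes $\delta\in(0,1)$ and returns a coloring whose law is within total variation distance $\delta$ of $\mu_V$. An \emph{FPRAS} returns a number that, with probability at least $3/4$, is within a factor $e^{\delta}$ of $Z_V$. Both must run in time polynomial in $|V|$ and $1/\delta$. Since the input is real, we charge unit cost for arithmetic, comparisons, exponentials, logarithms and uniform random numbers.

\begin{theorem}\label{thm:main}
For all $d\ge3$ and $q\ge2$ there are $\beta_0,\eps_0>0$ such that the following holds for all $\beta\ge\beta_0$ and $c_0>0$. Let $\Lambda=\{1,\dots,n\}^d$, let $N=n^d$, and let $h$ be $\eps_0$-weak. There are algorithms that, with probability at least $1-N^{-c_0}$ over $h$, are an efficient sampling scheme for $\mu_\Lambda$ and an FPRAS for $Z_\Lambda$.
\end{theorem}

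One event of probability $1-N^{-c_0}$ serves for all $\delta$. The degree of the polynomial depends only on $d,q,\beta,c_0$.

\subsection{Context and motivation: average-case complexity with external fields}

The ferromagnetic Ising model has an FPRAS on every graph when all fields have the same sign \cite{JS}. Goldberg and Jerrum \cite{GJ} showed that with arbitrary fields the problem is equivalent to \#BIS for $q=2$, and has no FPRAS for $q\ge3$ unless NP${}={}$RP. Random fields give a natural average-case version of these problems.

Helmuth, Lee, Perkins, Ravichandran and Wu \cite{HLPRW} gave algorithms for the Ising model on bounded-degree graphs when the variance of the field is large. Pointing to the different behavior of the model in dimensions $d=2$ and $d\ge3$, they posed the design of algorithms for weak disorder as an open problem. El Alaoui, Eldan, Gheissari and Piana \cite{EEGP} obtained a polynomial-time sampler on $\Z^d$ under weak spatial mixing in expectation; see \cite{Han} for related results on bounded-degree graphs. This hypothesis excludes long-range order.

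In the worst case, Liu and Yin \cite{LY} recently reached running time $\exp(O(k^{1/3}\log^{4/3}k))$ for log-supermodular weights on $k$ Boolean variables. This class contains the Ising model with arbitrary fields, but not the Potts model with fields for $q\ge3$. The contour algorithms of \cite{HPR,BCHPT,CHP} do work in ordered phases. They require that contours of size much larger than $\log N$ be negligible, which is not expected in a random field.

To our knowledge, Theorem~\ref{thm:main} gives the first polynomial-time algorithms in the ordered phase of the random field model on $\Z^d$, for any $q$ and $d$. It answers the question of \cite{HLPRW} for $d\ge3$ at low temperature.

\subsection{The random field Potts model on $\Z^d$}\label{sec:heur}

Imry and Ma \cite{IM} predicted that long-range order survives a weak random field exactly when $d\ge3$. For the Ising model this was proved in \cite{Imb,BK,AW}. Ding and Zhuang \cite{DZ} found a short proof of order that also covers the Potts model; see \cite{DLX,CZLZ} for extensions.

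The following heuristic, which we do not use in any proof, explains the algorithmic difficulty. A cube of side $L$ prefers a new color when the field in it has a bias of order $1/L$. This has probability $\exp(-\Theta(L^{d-2}))$. A box of volume $N$ should therefore contain droplets with $L^{d-2}\asymp\log N$, and these are present in typical samples. For $d=3$ they have area $\log^2N$ and volume $\log^3N$. Listing their possible boundaries takes time $N^{\Theta(\log N)}$, and even for $q=2$ the bound of \cite{LY} for a single droplet is superpolynomial. A \emph{cross-section} of the boundary, however, has size $L^{d-2}\asymp\log N$ in every dimension.

\subsection{Proof overview}

We take our basic strategy from \cite{BCHPT}. There, contours in a stable phase are summed using a polymer model, whose weights are ratios of partition functions. The unstable phase is handled by exhaustive search. This is affordable because a priori estimates show that the relevant objects have descriptions of length $O(\log N)$. In our setting stability varies from place to place, and the objects with short descriptions are cross-sections. The argument runs as follows.

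\begin{enumerate}
\item Sections~\ref{sec:poly} and~\ref{sec:cont} set up a polymer representation. Some of its weights are large. In place of the cluster expansion we therefore exchange disagreement clusters, following van den Berg \cite{vdB}. Such exchanges were recently used for low-temperature sampling on random graphs in \cite{GS}.
\item Section~\ref{sec:est} shows that a typical sample almost minimizes the \emph{zero-field} energy under all perturbations. This adapts the argument of \cite{DZ}, with the coarse-graining of \cite{Ch,FFS}. We deduce that unstable contours are rare. We also deduce upper and lower density estimates for large contours, modeled on those for minimal surfaces \cite{Mag}.
\item Section~\ref{sec:local} samples regions of diameter $m^{O(1)}$ in time $e^{O(m)}$, where $m\asymp\log(N/\delta)$. As in separator algorithms \cite{LT}, we cut a box in two and list the possible states on the cut. We list only the cross-sections of the contours that have not been summed out. The two halves are then not independent, and we correct for this by rejection. The exponents of the costs at different scales form a geometric series.
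\item Section~\ref{sec:global} combines local samples to prove Theorem~\ref{thm:main}.
\end{enumerate}

\section{Polymer models and dyadic cubes}\label{sec:poly}

We write $X\lesssim Y$ for $X\le CY$. Constants depend only on $d$ and $q$ until Section~\ref{sec:local}, and from there on also on $\beta$. Connectivity and distance refer to the nearest-neighbor graph. Diameters, the norm $|x-v|$ and the balls $\Ball(v,r)$ are those of $\ell_\infty$. A \emph{dyadic} number is one of $1,2,4,\dots$.

\subsection{Polymer models}
Let $F$ be a finite set of polymers with weights $K>0$ and a symmetric, reflexive incompatibility relation. Let $\Xi(F)=\sum_\Gamma\prod_{\gamma\in\Gamma}K(\gamma)$, summed over pairwise compatible $\Gamma\subset F$. Declare each polymer \emph{open} independently with probability $1-(1+K(\gamma))^{-2}\le2K(\gamma)$. A \emph{chain} is a nonempty sequence of polymers in which consecutive terms are incompatible.

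\begin{lemma}\label{lem:swap}
Let $A,D\subset F$. If the probability of an open chain in $F$ from $A$ to $D$ is at most $\theta\le1/2$, then
\[
\left|\log\frac{\Xi(F)\,\Xi(F\setminus(A\cup D))}{\Xi(F\setminus A)\,\Xi(F\setminus D)}\right|\le2\theta .
\]
\end{lemma}

\begin{proof}
The numerator and denominator are sums over pairs $(\Gamma,\Gamma')$. A polymer is present with conditional probability at most $K/(1+K)$ given the others. So in either sum $\Gamma\cup\Gamma'$ is stochastically dominated by the open polymers, and pairs whose union has no chain from $A$ to $D$ carry a fraction at least $1-\theta$ of the weight. For such a pair, exchange $\Gamma$ and $\Gamma'$ on those components of the incompatibility graph of $\Gamma\cup\Gamma'$ that meet $A$. This is a weight-preserving bijection between the chain-free pairs of the two sums.
\end{proof}

\subsection{Dyadic cubes}
A \emph{$j$-cube} is a set $2^jx+\{0,\dots,2^j-1\}^d$ with $x\in\Z^d$. Let $\nu_j(T)$ be the number of $j$-cubes meeting $T$. If $T$ has $\kappa$ components, then
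\begin{equation}\label{eq:cover}
\nu_j(T)\lesssim2^{-j}|T|+\kappa .
\end{equation}
To see this, cut a walk around a spanning tree of each component into pieces of length $2^j$.

Fix a cube of side $O(2^J)$ and let $k\le J$. A family $\cQ$ of $k$-cubes meeting this cube is determined by the forest of its ancestors up to level $J$. This forest has bounded degree and boundedly many possible roots. Hence
\begin{equation}\label{eq:forest}
\#\Big\{\cQ:\ \sum_{j=k}^J\nu_j\big(\textstyle\bigcup\cQ\big)\le z\Big\}\le e^{Cz}.
\end{equation}

A set $A$ occupying at most half of a cube $P$ sends at least $|A|^{(d-1)/d}$ edges to $P\setminus A$ \cite{BL}. Let $H_P(f)$ count the bichromatic edges of $f$ inside $P$. If $a$ is a most frequent value of $f$ on $P$, it follows that
\begin{equation}\label{eq:iso}
\#\{x\in P:f_x\ne a\}\le(2H_P(f))^{d/(d-1)}.
\end{equation}
In particular $|\supp f|\lesssim H(f)^{d/(d-1)}\le H(f)^{3/2}$ for finitely supported $f$.

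The next lemma is an estimate of the kind used for greedy lattice animals \cite{CGGK}.

\begin{lemma}\label{lem:rare}
Let $U$ be a cube of side at most $2^J$, let $r$ be a positive integer, and let $u\ge1$. Attach independent random variables to the vertices of $\Z^d$. For $v\in U$ let $\cE_v$ be an event of probability at most $p$ that is determined by the variables in $\Ball(v,r)$. With probability at least $1-e^{-u}$, every $T\subset U$ satisfies
\[
\#\{v\in T:\cE_v\text{ occurs}\}\lesssim r^d\big(p^{1/d}|T|+\kappa(J+1)+u\big),
\]
where $\kappa$ is the number of components of $T$.
\end{lemma}

\begin{proof}
We may assume $p\le1$. Let $k\le J$ be largest with $2^{kd}p\le1$. Consider a family of $k$-cubes whose forest has $z$ nodes, and let $Y$ count the events that occur in its union. These events split into $D=(2r+1)^d$ classes of independent events. H\"older's inequality gives $\E e^{Y/D}\le\exp(2p2^{kd}z)\le e^{2z}$. By \eqref{eq:forest} and Markov's inequality, with probability at least $1-e^{-u}$ we have $Y/D\le Cz+u$ for all families. For the family of $k$-cubes meeting $T$, we have $z\lesssim p^{1/d}|T|+\kappa(J+1)$ by \eqref{eq:cover} if $k<J$, and $z\le2^d$ if $k=J$.
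\end{proof}

\section{Contour model representations}\label{sec:cont}

A finite set $V$ is \emph{regular} if every $x\notin V$ is the corner of an orthant disjoint from $V$. The complement of a regular set is connected. Initial segments of a box in lexicographic order are regular, and so is the intersection of a regular set with a box. Fix a regular set $V$.

Let $\partial f$ be the set of endpoints of the bichromatic edges of $f$, so that $|\partial f|\asymp H(f)$. A \emph{contour} is a nonzero $\gamma\in\Omega_V$ with $\partial\gamma$ connected, and $\diam\gamma$ is the diameter of $\partial\gamma$. Two contours are \emph{compatible} if their boundaries are at distance at least $2$. Treating contours as functions lets us erase them by subtraction; the group structure of $\Z_q$ is also exploited in \cite{ABFW}.

\begin{lemma}\label{lem:decomp}
Every $f\in\Omega_V$ is uniquely a sum of pairwise compatible contours. Their boundaries are the components of $\partial f$.
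\end{lemma}

\begin{proof}
The bichromatic edges of a unit square all belong to one component of $\partial f$. So the restriction of the gradient of $f$ to one component sums to zero around every square. It is therefore the gradient of a unique finitely supported function. This function is constant on the infinite connected set $\Z^d\setminus V$, so it lies in $\Omega_V$. Conversely, in any such sum the gradient of each term must be one of these restrictions.
\end{proof}

Let $\Int\gamma$ be the union of the finite components of $\Z^d\setminus\partial\gamma$. The \emph{hull} of $\gamma$ is $\partial\gamma\cup\Int\gamma$. It contains $\supp\gamma$ and all neighbors of $\supp\gamma$. For compatible contours write $\gamma'<\gamma$ if $\partial\gamma'\subset\Int\gamma$; the hull of $\gamma'$ then lies in $\Int\gamma$. This is a partial order. Incomparable compatible contours have hulls at distance at least $2$, and are called \emph{mutually external}.

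Let $I(\gamma)$ be the set of $f\in\Omega_V$ all of whose contours are $<\gamma$. Equivalently, $f$ vanishes outside $\Int\gamma$ and within distance $2$ of $\partial\gamma$. A \emph{labelled contour} is a pair $(a,\gamma)$ with $a\in\Z_q$. Its weight is the usual Pirogov--Sinai ratio, as in \cite{HPR,BCHPT}:
\[
K_a(\gamma)=\frac{\sum_{f\in I(\gamma)}w^a(\gamma+f)}{\sum_{f\in I(\gamma)}w^a(f)},\qquad
w^a(f)=e^{-\beta H(f)+\beta\sum_v(h_v(a+f_v)-h_v(a))}.
\]
It depends only on the field in the hull. Labelled contours form a polymer model, in which compatibility ignores the labels. A family $F$ of labelled contours is \emph{hereditary} if, for each $(a,\gamma)\in F$, the members of $F$ below $\gamma$ are exactly the pairs $(a,\gamma')$ with $\gamma'<\gamma$.

\begin{lemma}\label{lem:polymer}
Let $F$ be hereditary and let $\Gamma\subset F$ be mutually external. The compatible subsets of $F$ whose set of maximal elements is $\Gamma$ have total weight
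\[
\prod_{(a,\gamma)\in\Gamma}\ \sum_{f\in I(\gamma)}w^a(\gamma+f).
\]
\end{lemma}

\begin{proof}
The total weight is $\prod_\Gamma K_a(\gamma)\,\Xi(\{(a,\gamma'):\gamma'<\gamma\})$. The weight $w^a$ is multiplicative over functions whose supports are at distance at least $2$. So by induction on $|F|$ and Lemma~\ref{lem:decomp}, each factor $\Xi$ equals $\sum_{f\in I(\gamma)}w^a(f)$.
\end{proof}

\section{Contour model estimates}\label{sec:est}

\subsection{Almost minimality}
Suppose $V$ lies in a cube of side $2^J$. We measure both the size of a set and how scattered it is by
\[
\|T\|=\max_{0\le j\le J}(j+1)^4\nu_j(T).
\]
A function $\pi\in\Omega_V$ is determined by $\partial\pi$ and its values there. So by \eqref{eq:forest} at most $e^{Cz}$ functions $\pi\in\Omega_V$ have $\|\partial\pi\|\le z$. Define
\[
X_\pi=\log\sum_{f\in\Omega_V}e^{-\beta H(f)+\beta h(f+\pi)}-\log Z_V .
\]

\begin{defn}
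A coloring $\sigma\in\Omega_V$ is \emph{$(\eta,u)$-minimal} if, for all $\pi\in\Omega_V$,
\begin{equation}\label{eq:min}
H(\sigma)-H(\sigma-\pi)\le\eta\big(\|\partial\pi\|+\sqrt{u|\supp\pi|}+u\big).
\end{equation}
\end{defn}

\begin{prop}\label{prop:min}
For each $\eta>0$ the following holds if $\beta$ is large and $\eps$ is small, uniformly in $V$, $J$ and $u\ge1$. With probability at least $1-e^{-u}$, an $\eps$-weak field satisfies
\begin{equation}\label{eq:X}
|X_\pi|\le\tfrac12\eta\beta\big(\|\partial\pi\|+\sqrt{u|\supp\pi|}\big)\qquad\text{for all }\pi\in\Omega_V .
\end{equation}
On this event, a sample from $\mu_V$ is $(\eta,u)$-minimal with probability at least $1-e^{-u}$.
\end{prop}

\begin{proof}
We prove \eqref{eq:X} in Appendix~\ref{app}. Substituting $f=\sigma-\pi$ shows that
\[
\mu_V\big(H(\sigma)-H(\sigma-\pi)\ge t\big)\le e^{-\beta t+X_\pi}.
\]
So \eqref{eq:min} fails with probability at most $\sum_{\pi\ne0}e^{-\eta\beta(\|\partial\pi\|/2+u)}$. This is at most $e^{-u}$ when $\eta\beta$ is large.
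\end{proof}

Below, $\eta$ is a sufficiently small constant depending on $d$ and $q$. It determines $\beta_0$ and $\eps_0\le1$, and we assume from now on that $\beta\ge\beta_0$ and that $h$ is $\eps_0$-weak.

\begin{lemma}\label{lem:sparse}
Let $u\ge(J+1)^4$ and let $\sigma$ be $(\eta,u)$-minimal. Every finite connected set $T$ satisfies $|T\cap\supp\sigma|\lesssim\eta(|T|+u^3)$, with a constant independent of $\eta$.
\end{lemma}

\begin{proof}
Fix a dyadic $r$. Let $\pi$ be the sum of the contours $\gamma$ of $\sigma$ that have $r\le H(\gamma)<2r$ and whose support meets $T$. Suppose there are $t\ge1$ of them. For $2^j<r$, \eqref{eq:cover} gives $\nu_j(\partial\pi)\lesssim tr2^{-j}$. Each of these contours lies within distance $O(r)$ of $T$, so for $2^j\ge r$,
\[
\nu_j(\partial\pi)\lesssim\min(t,\,2^{-j}|T|+1)\lesssim2^{-j/2}\sqrt{t|T|}+1.
\]
Thus $\|\partial\pi\|\lesssim tr+\sqrt{t|T|}+u$. Also $\sqrt{u|\supp\pi|}\lesssim\sqrt u\,(tr)^{3/4}\le tr+u^2$. The left side of \eqref{eq:min} is at least $tr$, so for small $\eta$ we get $tr\lesssim\eta\sqrt{t|T|}+\eta u^2$. Hence either $t\lesssim\eta^2|T|r^{-2}$ or $tr\lesssim\eta u^2$.

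The supports of these contours have total size $O(tr^{3/2})$. In the first case this is $O(\eta^2|T|r^{-1/2})$. In the second it is $O(\eta u^2r^{1/2})$, and $r\lesssim u^2$. Now sum over $r$.
\end{proof}

\subsection{Stability of small contours}
Proposition~\ref{prop:min} concerns a fixed domain, whereas $K_a(\gamma)$ involves the interior of $\gamma$. Lemma~\ref{lem:sparse} lets us pass from one to the other.

\begin{lemma}\label{lem:K}
Let $A$ be a large constant, and let $\beta_0$ and $1/\eps_0$ be large in terms of $A$. Fix a vertex $v$ and a dyadic $r$. With probability at least $1-2qe^{-Ar^{1/3}}$, all labelled contours with $v\in\partial\gamma$ and $r\le\diam\gamma<2r$ satisfy $K_a(\gamma)\le e^{-\beta H(\gamma)/2}$.
\end{lemma}

\begin{proof}
By symmetry and a union bound it suffices to treat $a=0$. Apply Proposition~\ref{prop:min} to $V'=V\cap\Ball(v,2r)$ with $2^J=8r$ and $u=Ar^{1/3}\ge(J+1)^4$. Since $\E e^{|h_x|/\eps_0}\le3$, a union bound shows that, except with probability $e^{-Ar}$, every connected $T\ni v$ with $|T|\ge r$ has $\sum_{x\in T}|h_x|\le\eta|T|$. Assume both events.

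Let $T$ consist of the vertices within distance $2$ of $\partial\gamma$, so $r\le|T|\lesssim H(\gamma)$. Let $\mathcal A$ be the set of $f\in\Omega_{V'}$ that vanish on $T$. Each $f\in\mathcal A$ is the sum of an element of $I(\gamma)$ and a function supported outside the hull. The latter contributes the same factor to $w(f)$ and to $w(\gamma+f)$. Moreover $H(\gamma+f)=H(\gamma)+H(f)$. Therefore
\[
K_0(\gamma)=\frac{\sum_{f\in\mathcal A}w(\gamma+f)}{\sum_{f\in\mathcal A}w(f)}\le\frac{e^{-\beta H(\gamma)+X_\gamma}}{\mu_{V'}(\mathcal A)} .
\]
By \eqref{eq:X} and \eqref{eq:cover}, $X_\gamma\lesssim\eta\beta(H(\gamma)+u^2)\lesssim\eta A^3\beta H(\gamma)$.

By Lemma~\ref{lem:sparse}, with probability at least $1/2$ a sample from $\mu_{V'}$ is nonzero at only $O(\eta A^3H(\gamma))$ vertices of $T$. Setting it to zero on $T$ changes $\log w$ by $O(\eta A^3\beta H(\gamma))$, and this map is at most $q^{|T|}$-to-one. So
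\[
\mu_{V'}(\mathcal A)\ge\tfrac12q^{-|T|}e^{-C\eta A^3\beta H(\gamma)}.
\]
Choose $\eta$ small in terms of $A$, and then $\beta_0$ large.
\end{proof}

Open the labelled contours as in Section~\ref{sec:poly}. Consider the union of the boundaries of the open contours with $\partial\gamma\subset\Ball(v,2r)$. Let $\theta_v(r)$ be the probability, given $h$, that this union contains a path from $v$ to the complement of $\Ball(v,r)$. Put $\alpha=1/(14d)$, and call $v$ \emph{$r$-good} if
\[
\theta_v(r)\le e^{-r^\alpha}\qquad\text{and}\qquad|h_x|\le r\ \text{ for all }x\in\Ball(v,r).
\]
This depends only on the field in $\Ball(v,2r)$. It can be decided in time $e^{O(r^d)}$: compute the weights by brute force, and update the law of the union one contour at a time.

\begin{lemma}\label{lem:good}
There is a dyadic $r_0$ such that, for every dyadic $r\ge r_0$, each vertex is $r$-good with probability at least $1-e^{-r^\alpha}$.
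\end{lemma}

\begin{proof}
We use the joint law of the field and the open contours, attaching the uniform variable that opens a contour to the first vertex of its boundary. For dyadic $\rho$, let $\cE_x^\rho$ be the event that $x$ is on the boundary of an open contour with diameter in $[\rho,2\rho)$. It is determined by the variables in $\Ball(x,2\rho)$. At most $e^{Ck}$ contours have $x\in\partial\gamma$ and $H(\gamma)=k$. So by Lemma~\ref{lem:K} the event has probability at most $p_\rho=Ce^{-A\rho^{1/3}}$, with $C$ independent of $A$.

Except with probability $O(r^d\exp(-r^{1/(12d)}))$, no $\cE^\rho_x$ with $\rho>r^{1/(4d)}$ and $x\in\Ball(v,r)$ occurs. For each smaller $\rho$, apply Lemma~\ref{lem:rare} in $\Ball(v,r)$ with $u=\sqrt r$. On the resulting event, a self-avoiding path of $r$ vertices from $v$ has at most
\[
C\sum_{\rho\le r^{1/(4d)}}\rho^d\big(p_\rho^{1/d}r+\sqrt r\big)\le r/2+O(r^{3/4})<r
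\]
vertices on open boundaries, once $A$ is fixed large enough and $r$ is large. Hence $\E\theta_v(r)\le\exp(-r^{1/(13d)})$ for large $r$. Markov's inequality and the bound $\mathbb P(|h_x|>r)\le2e^{-r^2}$ finish the proof.
\end{proof}

Increase $r_0$ so that $\sum_{\text{dyadic }\rho\ge r}e^{-\rho^\alpha}\le r^{-d-1}\le1/2$ for all $r\ge r_0$.

\subsection{Geometry of large contours}\label{sec:param}
From here to the end of Section~\ref{sec:local}, $m$ is a large integer and $V$ lies in a cube of side at most $3m^{12}$. Let $U$ be a cube of side $2^J\asymp m^{12}$ that contains this cube with a margin of $3$. Set
\[
\ell=2^{\lceil\sqrt J\rceil},\qquad L=m^{1/(d-2)},\qquad M=mL=L^{d-1}.
\]
We will often use that $J^C=o(\ell)$ and $\ell^C=m^{o(1)}$ for every fixed $C$.

The third part of the next lemma says that large contours have few thin tentacles. Without it, the description length of a cross-section could be too large by a factor $\log m$.

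\begin{lemma}\label{lem:geom}
Let $\sigma$ be $(\eta,m)$-minimal. Let $f$ be the sum of its contours of diameter at least $\ell$, and let $S=\partial f$. Then
\begin{enumerate}
\item $|S|\lesssim M$;
\item $|S\cap P|\lesssim\rho^{d-1}+\sqrt{m\rho^d}+m$ for every cube $P$ of side $\rho$;
\item $\nu_k(S)\lesssim M2^{-5k/4}$ whenever $2^k\le\sqrt\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\pi=\sum_P(f-a_P)\mathbf 1_P$, where the $a_P$ are colors and the cubes $P$ are at mutual distance at least $2$. Inside $P$, subtracting $\pi$ from $\sigma$ removes the bichromatic edges of $f$ and changes no other gradient. So
\begin{equation}\label{eq:surgery}
H(\sigma)-H(\sigma-\pi)\ge\sum_P\big(H_P(f)-2d\,\#\{x\text{ in the outer layer of }P:f_x\ne a_P\}\big).
\end{equation}

(1) Take $\pi=f$ in \eqref{eq:min}. The set $S$ has at most $|S|/\ell$ components, so $\|S\|\lesssim|S|$ by \eqref{eq:cover}. For small $\eta$ we get $H(f)\lesssim(mH(f)^{d/(d-1)})^{1/2}+m$. Thus $H(f)\lesssim m^{(d-1)/(d-2)}=M$.

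(2) Take $\pi=f\mathbf 1_P$. Then $\partial\pi$ lies in the union of $S\cap P$ and the set of endpoints of edges leaving $P$. All components of this union but one are components of $S$. So $\|\partial\pi\|\lesssim H_P(f)+\rho^{d-1}+m$. Now \eqref{eq:min} and \eqref{eq:surgery} give the stated bound for $H_P(f)$, and hence for $|S\cap P|$.

(3) Let $\rho=2^k$. By (1) we may assume that $\rho$ exceeds a large constant. Let $\cQ$ be the family of $k$-cubes meeting $S$, and let $t=|\cQ|$. Write $iQ$ for the cube concentric with $Q$ of side $i\rho$. Call $Q\in\cQ$ \emph{thin} if $|S\cap7Q|\le\rho^{5/4}$. By (1), $O(M\rho^{-5/4})$ cubes are not thin, so we may assume that at least half are thin. Choose $\Omega(t)$ thin cubes for which the cubes $7Q$ are disjoint.

For a chosen $Q$, let $a_Q$ be a most frequent value of $f$ on $7Q$. By \eqref{eq:iso}, $f\ne a_Q$ at $O(\rho^{15/8})$ vertices of $7Q$. By averaging, there is a concentric cube $P_Q$ with $3Q\subset P_Q\subset5Q$ whose outer layer has $O(\rho^{7/8})$ vertices that lie in $S$ or have $f\ne a_Q$. If $P_Q\not\subset V$, then by regularity $f$ vanishes on at least $\rho^d$ vertices of $7Q$, which forces $a_Q=0$. Hence
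\[
\pi=\sum_Q(f-a_Q)\mathbf 1_{P_Q}\in\Omega_V .
\]

Let $E=\sum_QH_{P_Q}(f)$. The set $S$ contains a path from $Q$ to the outside of $P_Q$, so $E\gtrsim t\rho$. By \eqref{eq:surgery}, $H(\sigma)-H(\sigma-\pi)\ge E/2$. Also $|\supp\pi|\lesssim t\rho^{15/8}\lesssim E\rho$.

We claim that $\|\partial\pi\|\lesssim E$. The set $\partial\pi$ is covered by the sets $S\cap P_Q$ and $O(t\rho^{7/8})$ further vertices. Each component of $S\cap P_Q$ reaches the outer layer of $P_Q$. So for $j\le k$, \eqref{eq:cover} gives
\[
(j+1)^4\nu_j(\partial\pi)\lesssim E+t(k+1)^4\rho^{7/8}\lesssim E.
\]
Each component of $\bigcup\cQ$ contains at least $\sqrt\ell$ cubes. So for $j>k$, \eqref{eq:cover} on the lattice of $k$-cubes gives $\nu_j(\partial\pi)\lesssim\nu_j(S)\lesssim t2^{k-j}+t/\sqrt\ell$. Thus $(j+1)^4\nu_j(\partial\pi)\lesssim t\rho$, and the claim follows.

Now \eqref{eq:min} gives $E\lesssim\sqrt{mE\rho}+m$. Hence $E\lesssim m\rho$, and $t\lesssim m\le M\rho^{-5/4}$.
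\end{proof}

\section{Sampling in small regions}\label{sec:local}

This section proves the following result. We keep the notation of Section~\ref{sec:param}, and set $h=0$ outside $V$.

\begin{prop}\label{prop:local}
There is an algorithm that, given $m$, a regular set $V$ in a cube of side at most $3m^{12}$, and $h$, returns an element of $\Omega_V$ in time $e^{O(m)}$. For large $m$, with probability at least $1-e^{-m/2}$ over $h$, the law of its output is within total variation distance $2e^{-m}$ of $\mu_V$.
\end{prop}

\subsection{Summing out tame contours}
A vertex of $U$ is \emph{bad} if it is not $\ell$-good. If $v$ is not bad, let $R_v$ be the least dyadic $R\ge r_0$ such that $v$ is $r$-good for all dyadic $r\in[R,\ell]$. A contour is \emph{tame} if its diameter is less than $\ell$ and its hull has no bad vertex. All of this can be computed in time $e^{o(m)}$.

Suppose $v$ is not bad, and $r\in[R_v,\ell]$ is dyadic. Consider open chains of tame contours whose first boundary contains $v$ and whose last boundary is not contained in $\Ball(v,r)$. The probability that such a chain exists is at most
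\begin{equation}\label{eq:chain}
\sum_{\text{dyadic }\rho\in[r,\ell]}\theta_v(\rho)\le\sum_{\text{dyadic }\rho\in[r,\ell]}e^{-\rho^\alpha}.
\end{equation}
Indeed, stop the chain at the first boundary that leaves $\Ball(v,r)$. The union of the boundaries so far is connected and lies in $\Ball(v,2\ell)$. So for some dyadic $\rho\in[r,\ell]$ it lies in $\Ball(v,2\rho)$ but not in $\Ball(v,\rho)$.

For a box $B\subset U$, let $\Omega(B)$ be the set of restrictions to $B$ of elements of $\Omega_V$. For $s\in\Omega(B)$, define $\partial s$ and the weight $w_B(s)$ using only the vertices and edges of $B$. Let $[\gamma]$ be the set of vertices within distance $2$ of the hull of $\gamma$. For any $s\colon B\to\Z_q$, put
\[
F_B(s)=\{(a,\gamma):\gamma\text{ is tame},\ [\gamma]\subset B,\ s\equiv a\text{ on }[\gamma]\}.
\]
This family is hereditary. Let $\cC_B(s)$ be the set of colorings obtained by adding to $s$ a compatible set of contours from $F_B(s)$. By Lemma~\ref{lem:polymer},
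\begin{equation}\label{eq:W}
W_B(s):=w_B(s)\,\Xi(F_B(s))=\sum_{\sigma\in\cC_B(s)}w_B(\sigma).
\end{equation}

A tame contour $\gamma$ \emph{occurs} in $\sigma\in\Omega(B)$ if $[\gamma]\subset B$, the set $\partial\gamma$ is a component of $\partial\sigma$, and $\sigma$ and $\gamma$ have the same gradient on the edges meeting $\partial\gamma$. Let $\red_B\sigma$ be $\sigma$ minus all tame contours that occur in it. Call $s$ \emph{reduced} if $\red_Bs=s$. We record three facts.

\begin{itemize}
\item[(R1)] We have $\sigma\in\cC_B(\red_B\sigma)$. Indeed, if $\gamma$ occurs in $\sigma$, then the proof of Lemma~\ref{lem:decomp} shows that each component of $\partial\sigma$ in $\Int\gamma$ is the boundary of an occurring tame contour. So $\red_B\sigma$ is constant on $[\gamma]$.
\item[(R2)] If $\sigma\in\cC_B(s)$, the tame contours that occur in $\sigma$ are those that occur in $s$ and those that were added. Hence $\cC_B(s)\subset\cC_B(\red_Bs)$, and the sets $\cC_B(s)$ with $s$ reduced partition $\Omega(B)$.
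\item[(R3)] Reduction creates no bichromatic edge and does not change the three outermost layers of $B$. A reduced coloring restricts to a reduced coloring of any sub-box.
\end{itemize}

\begin{lemma}\label{lem:tame}
For every field, box $B$ and $s\in\Omega(B)$, we can deterministically compute in time $e^{o(m)}$ a number $\widetilde W_B(s)$ within a factor $2$ of $W_B(s)$. In the same time we can run a trial that returns each $\sigma\in\cC_B(s)$ with probability exactly $w_B(\sigma)/(4\widetilde W_B(s))$, and otherwise fails.
\end{lemma}

\begin{proof}
The polymer model on $F_B(s)$ can be sampled by visiting the vertices in order. Let $F$ be the family that remains on reaching $v$. We either select a polymer with $v$ on its boundary and delete everything incompatible with it, or select nothing and delete all polymers with $v$ on their boundary. If $A$ is the deleted set, this choice has probability $\Xi(F\setminus A)/\Xi(F)$, times the weight of the selected polymer if there is one.

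Let $D$ consist of the members of $F$ whose boundary is not contained in $\Ball(v,2\ell)$. We use the probabilities for $F\setminus D$ in place of those for $F$. They can be computed in time $e^{O(\ell^d)}$. Each member of $A$ has a boundary vertex in $\Ball(v,\ell)$, and this vertex is not bad. By Lemma~\ref{lem:swap} and \eqref{eq:chain}, the logarithm of each probability changes by at most $2(2\ell+1)^de^{-\ell^\alpha}\le1/(2|U|)$.

So the procedure returns each compatible set $\Gamma$ with a computable probability $p(\Gamma)$ that is within a factor $e^{1/2}$ of $\prod_\Gamma K/\Xi(F_B(s))$. Put $\widetilde W_B(s)=w_B(s)/p(\emptyset)$. For the trial, draw $\Gamma$ and keep it with probability $p(\emptyset)\prod_\Gamma K/(4p(\Gamma))\le1$. For each maximal $(a,\gamma)\in\Gamma$, draw $f\in I(\gamma)$ with probability proportional to $w^a(\gamma+f)$, and add $\gamma+f$ to $s$. Lemma~\ref{lem:polymer} gives the stated output probabilities.
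\end{proof}

\subsection{Cuts}
A box $B$ with longest side $\rho$ is \emph{small} if $\rho\le m^{1/d}$. Otherwise, fix one of its longest sides. A \emph{cut} of $B$ divides it, perpendicular to that side, into boxes $B_1,B_2$ of thickness at least $\rho/3$. There are at least $\rho/4$ cuts.

The \emph{slab} of a cut consists of the three layers of $B$ on each side of it, and the \emph{inner slab} of the two layers on each side. The \emph{trace} of $s$ is its restriction to the slab. A contour \emph{crosses} the cut if $[\gamma]$ lies in $B$ and meets both $B_1$ and $B_2$. Its boundary then meets the inner slab. For a function $y$ on edges, let $y(s)$ be the sum of $y$ over the bichromatic edges of $s$.

The next lemma says that the interaction across a cut depends only on the trace, up to an error charged to nearby bichromatic edges.

\begin{lemma}\label{lem:cut}
For every field and every cut $c$ of $B$ there are a function $g_c$ of the trace and an edge function $y_c$ with values in $|U|^{-1}\Z_{\ge0}$, both computable in time $e^{o(m)}$, with the following properties. If $s\in\Omega(B)$ has trace $\xi$ and restrictions $s_1,s_2$, then
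\begin{equation}\label{eq:cut}
\left|\log\frac{\widetilde W_B(s)}{\widetilde W_{B_1}(s_1)\widetilde W_{B_2}(s_2)}-g_c(\xi)\right|\le y_c(s)+C_1 .
\end{equation}
Moreover, if $n_r$ counts the vertices $v$ with $R_v=r$ and $\Ball(v,2r)\cap\partial s\ne\emptyset$, then
\begin{equation}\label{eq:sumy}
\sum_cy_c(s)\lesssim|\partial s|+\sum_{\text{dyadic }r\in(r_0,\ell]}r^{2d+1}\min(|\partial s|,n_r).
\end{equation}
\end{lemma}

\begin{proof}
Order the inner slab. Assign each crossing contour to the first vertex of the inner slab on its boundary. Delete the crossing contours from $F_B(s)$, one vertex at a time, and let $\phi_v(s)\ge0$ be the decrease in $\log\Xi$ at $v$. The family that remains is $F_{B_1}(s_1)\cup F_{B_2}(s_2)$, and its two parts do not interact. If $k(\xi)$ counts the bichromatic edges between $B_1$ and $B_2$, then
\[
\log\frac{W_B(s)}{W_{B_1}(s_1)W_{B_2}(s_2)}=-\beta k(\xi)+\sum_v\phi_v(s).
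\]
Bad vertices contribute zero, and we omit them from sums over $v$.

Define $\phi_v^r$ in the same way, using only contours with boundary in $\Ball(v,r)$. By Lemma~\ref{lem:swap} and \eqref{eq:chain},
\[
|\phi_v-\phi_v^r|\le2r^{-d-1}\quad\text{for dyadic }r\in[R_v,\ell],\qquad|\phi_v-\phi^\ell_v|\le2e^{-\ell^\alpha}\le|U|^{-1}.
\]
The function $\Xi$ is increasing and submultiplicative in the family. Treating each label separately and using Lemma~\ref{lem:polymer}, we get $\phi_v^{R_v}\le\sum_a\log\sum_fw^a(f)$, where $f$ ranges over functions supported in $\Ball(v,R_v)$. Since $v$ is $R_v$-good, it follows that $\phi_v\lesssim R_v^{d+1}$. These bounds hold for all functions on $B$, including the constants.

Let $a=s_v$, and let $\Delta$ be the $\ell_\infty$ distance from $v$ to $\partial s$. If $2r<\Delta$, then $s$ is constant on $\Ball(v,r+2)\cap B$, so $\phi^r_v(s)=\phi^r_v(a)$. When $\Delta>2R_v$ we use the largest dyadic $r\le\ell$ with $2r<\Delta$. Otherwise we use $\phi_v\lesssim R_v^{d+1}$. In either case,
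\[
|\phi_v(s)-\phi_v^\ell(a)|\lesssim\frac1{|U|}+\sum_{x\in\partial s}\psi_v(x),\qquad
\psi_v(x)=R_v^{d+1}\mathbf 1_{|x-v|\le2R_v}+(1+|x-v|)^{-d-1}.
\]
Put $g_c(\xi)=-\beta k(\xi)+\sum_v\phi^\ell_v(\xi_v)$. Let $y_c(\{x,x'\})$ be $C\sum_v(\psi_v(x)+\psi_v(x'))$, rounded up to a multiple of $|U|^{-1}$. This gives \eqref{eq:cut}.

Each vertex lies in at most four inner slabs, and $(1+|x-v|)^{-d-1}$ is summable over $v$. The number of pairs $(x,v)$ with $x\in\partial s$, $R_v=r$ and $|x-v|\le2r$ is $O(r^d\min(|\partial s|,n_r))$. This gives \eqref{eq:sumy}.
\end{proof}

The \emph{length} of a trace $\xi$ is $\tau(\xi)=\sum_{j=0}^J\nu_j(\partial\xi)$. By \eqref{eq:forest}, a cut has $e^{O(b)}$ traces of length at most $b$, for $b\ge1$. They can be listed in time $e^{O(b)}m^{O(1)}$ by listing the forests and the colors on their leaves. Give a box with longest side $\rho$ the \emph{budget}
\[
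b(B)=\big\lceil C_2\,m\min\{(\rho/L)^{1/6},\,L/\rho\}\big\rceil ,
\]
where $C_2$ is a large constant. Any $d$ successive cuts shrink the longest side to at most $2/3$ of its value. So a sequence of boxes obtained from $U$ by successive cuts has $O(J)$ terms, and along it
\begin{equation}\label{eq:budget}
\sum b(B)=O(m).
\end{equation}

\begin{defn}
A coloring $s\in\Omega(B)$ is \emph{decomposable} if $B$ is small, or if there is a cut $c$ such that $y_c(s)\le b(B)$, the trace of $s$ has length at most $b(B)$, and both restrictions of $s$ are decomposable.
\end{defn}

Decomposability depends only on the set of bichromatic edges, and it is preserved when this set shrinks.

\begin{lemma}\label{lem:dec}
With probability $1-O(Je^{-m})$ over $h$, the coloring $\red_U\sigma$ is decomposable for every $(\eta,m)$-minimal $\sigma\in\Omega_V$.
\end{lemma}

\begin{proof}
For each dyadic $r\in[r_0,\ell]$, apply Lemma~\ref{lem:rare} with $u=m$ to the events that a vertex is not $r$-good, using Lemma~\ref{lem:good}. Assume all the conclusions. Taking $T=U$ shows that there are $O(\ell^dm)$ bad vertices. Hence $\partial(\red_U\sigma)=S\cup S'$, where $S$ is as in Lemma~\ref{lem:geom} and $|S'|\lesssim\ell^{2d}m$.

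Let $B$ be any box with longest side $\rho>m^{1/d}$, and let $s$ be the restriction of $\red_U\sigma$ to $B$. Let $\xi_c$ be its trace at the cut $c$, and put $\lambda=\min(1,\rho/L)$. We show that
\begin{equation}\label{eq:avg}
\sum_c\big(y_c(s)+\tau(\xi_c)\big)\lesssim M\lambda^{7/6}.
\end{equation}
Dividing by the number of cuts then gives a cut within the budget, and the lemma follows by induction on $B$.

We have $\lambda\ge L^{-2/3}$, so $M\lambda^{4/3}\ge mL^{1/9}$, which exceeds $m\ell^C$ for every fixed $C$. Let $P$ be a cube of side $O(\rho)$ that contains every vertex within distance $\rho$ of $B$. Parts (1) and (2) of Lemma~\ref{lem:geom} give
\begin{equation}\label{eq:area}
|S\cap P|\lesssim M\lambda^{4/3},\qquad|\partial s|\lesssim M\lambda^{4/3}.
\end{equation}

\emph{The terms $y_c$.} We claim that $n_r\lesssim Mr^{-16(d+1)}$ for $r_0<r\le\ell$. A vertex with $R_v=r$ is not $(r/2)$-good; put $p=e^{-(r/2)^\alpha}$. If $r\ge J^{2/\alpha}$, then $p^{1/d}|U|\le1$, and taking $T=U$ gives $n_r\lesssim r^dm$. Otherwise take $T=U\cap\bigcup_{x\in S}\Ball(x,2r)$, which has $O(r^dM)$ vertices and $O(M/\ell)$ components. Adding the vertices near $S'$, we get
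\[
n_r\lesssim r^d\big(p^{1/d}r^dM+MJ/\ell+m\big)+\ell^{3d}m .
\]
In both cases the claim follows. Now use $\min(X,Y)\le X^{7/8}Y^{1/8}$ and \eqref{eq:area} in \eqref{eq:sumy}. The term indexed by $r$ is $O(M\lambda^{7/6}/r)$, so $\sum_cy_c(s)\lesssim M\lambda^{7/6}$.

\emph{The lengths.} Let $k$ be largest with $2^k\le\sqrt\ell$, and let $j\le k$. A $j$-cube that meets $S$ has at least $2^j$ vertices of $S$ within distance $2^j$. So $2^j\nu_j(S\cap B)\lesssim|S\cap P|$. Combining this with Lemma~\ref{lem:geom}(3) and the bound on $|S'|$ gives
\[
2^j\nu_j(\partial s)\lesssim\min\big(M\lambda^{4/3},M2^{-j/4}\big)\le M\lambda^{7/6}2^{-j/32}.
\]
A $j$-cube meets $O(2^j)$ slabs, so the same bound holds for $\sum_c\nu_j(\partial\xi_c)$. For $j>k$ we use $\nu_j\le\nu_k$ and $J2^{-k/32}\le1$. Summing over $j$ proves \eqref{eq:avg}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
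We first sample a reduced decomposable $s\in\Omega(U)$ with probability nearly proportional to $\widetilde W_U(s)$. This part of the argument applies to every field.

\subsubsection{Tasks and plans}
A \emph{task} $\cT$ consists of a box $B$, prescribed colors at some vertices in its three outermost layers, and a list of constraints of the form $y(s)\le z$. Its \emph{solutions} are the reduced decomposable $s\in\Omega(B)$ that have the prescribed colors and satisfy the constraints. Let $Z(\cT)$ be the sum of $\widetilde W_B(s)$ over the solutions. The root task has box $U$, with no prescribed colors and no constraints. Tasks on small boxes are solved by brute force in time $e^{O(m)}$.

Suppose $B$ is not small, and write $b=b(B)$. A \emph{plan} for $\cT$ consists of:
\begin{enumerate}
\item a cut $c$, and a trace $\xi$ of length at most $b$ that agrees with the prescribed colors;
\item for each constraint $y(s)\le z$ of $\cT$, and for the new constraint $y_c(s)\le b$, a splitting $z=z_0+z_1+z_2$ in $|U|^{-1}\Z_{\ge0}$, where $z_0$ is the sum of $y$ over the bichromatic edges of $\xi$ between $B_1$ and $B_2$.
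\end{enumerate}
A plan defines tasks $\cT_1,\cT_2$ on $B_1,B_2$. The task $\cT_i$ inherits the colors prescribed by $\cT$ and by $\xi$, and has the constraints $y(s)\le z_i$. The plan \emph{produces} each coloring obtained by gluing a solution of $\cT_1$ to a solution of $\cT_2$.

A task descended from the root has $O(J)$ constraints, each with $z=O(m)$. So it has $e^{O(b+J^2)}$ plans. By \eqref{eq:budget} there are $e^{O(m+J^3)}=e^{O(m)}$ tasks in all. Whether a coloring solves a task can be decided in time $e^{o(m)}$, using dynamic programming over sub-boxes for decomposability.

By (R3), every solution of $\cT$ is produced by some plan. Conversely, a produced coloring meets all the requirements of $\cT$, except that it need not be reduced. The following inequality controls these extra colorings: for each plan,
\begin{equation}\label{eq:over}
\sum_{s\text{ produced}}W_B(s)\le\sum_{s'\text{ solves }\cT}W_B(s').
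\end{equation}

To prove it, let $s$ be produced by the plan. By (R3), $\red_Bs$ solves $\cT$, and by (R2), $\cC_B(s)\subset\cC_B(\red_Bs)$. In view of \eqref{eq:W}, it remains to show that $s$ is determined by the plan and any $\sigma\in\cC_B(s)$. Both halves of $s$ are reduced, so every tame contour that occurs in $s$ crosses the cut. Its boundary meets the inner slab, and hence meets $\partial\xi$. The contours added to form $\sigma$ have boundaries disjoint from $\partial s\supset\partial\xi$. So $s$ is $\sigma$ minus those occurring tame contours whose boundaries avoid $\partial\xi$. This proves \eqref{eq:over}.

Combining \eqref{eq:cut} and \eqref{eq:over}, and summing over plans, we obtain
\begin{equation}\label{eq:Y}
Y:=\sum_{\text{plans}}e^{g_c(\xi)}Z(\cT_1)Z(\cT_2)\le e^{O(b+J^2)}Z(\cT).
\end{equation}
In particular, $Y=0$ exactly when $Z(\cT)=0$.

\subsubsection{The recursion}
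Working from the leaves to the root, we equip each task with an estimate $\widehat Z(\cT)$ and, if it has solutions, a sampler. We say they have \emph{error} $\zeta$ if $\widehat Z(\cT)$ is within a factor $e^\zeta$ of $Z(\cT)$, and the sampler returns only solutions, each with probability within a factor $e^\zeta$ of $\widetilde W_B(s)/Z(\cT)$.

Suppose all subtasks of $\cT$ have error $\zeta\in[e^{-2m},1]$. Define $\widehat Y$ as in \eqref{eq:Y}, using the estimates. If $\widehat Y=0$, set $\widehat Z(\cT)=0$. Otherwise a \emph{trial} is as follows.
\begin{enumerate}
\item Choose a plan with probability $e^{g_c(\xi)}\widehat Z(\cT_1)\widehat Z(\cT_2)/\widehat Y$.
\item Sample solutions $s_1,s_2$ of its subtasks independently, and glue them to form $s$.
\item Reject unless $s$ is reduced and the plan is the first, in a fixed order, that produces $s$.
\item Accept with probability $\widetilde W_B(s)\big/\big(e^{g_c(\xi)+b+C_1}\widetilde W_{B_1}(s_1)\widetilde W_{B_2}(s_2)\big)$.
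\end{enumerate}
The last quantity is at most $1$ by \eqref{eq:cut}. A trial accepts each solution $s$ with probability within a factor $e^{4\zeta}$ of $\widetilde W_B(s)/(e^{b+C_1}\widehat Y)$. By \eqref{eq:Y}, its total acceptance probability is at least $e^{-O(b+J^2)}$.

The sampler for $\cT$ repeats trials until one is accepted. To obtain $\widehat Z(\cT)$, we run $e^{O(m)}$ trials and multiply the fraction accepted by $e^{b+C_1}\widehat Y$. By a Chernoff bound, we can ensure that this fraction is within a factor $\exp(e^{-2m})$ of its mean, except with probability $e^{-2m}$ divided by the number of tasks. Then $\cT$ has error $8\zeta$. The depth is $O(J)$, so with probability at least $1-e^{-2m}$ all tasks have error $m^{O(1)}e^{-2m}$.

The estimates are computed once and stored. Given accurate estimates, the expected time $t(\cT)$ for one sample satisfies
\[
t(\cT)\le e^{O(b+J^2)}\big(e^{O(m)}+2\max_{\cT'}t(\cT')\big),
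\]
where $\cT'$ ranges over the subtasks. By \eqref{eq:budget}, $t(\cT)=e^{O(m)}$. So computing all the estimates also takes expected time $e^{O(m)}$, as long as they remain accurate.

\subsubsection{Restoring the tame contours}
Sample a solution $s$ of the root task and run the trial of Lemma~\ref{lem:tame}. It succeeds with probability at least $1/8$. Repeat both steps until it does. By (R2), the output has law within a factor $\exp(m^{O(1)}e^{-2m})$ of $\mu_V$ conditioned on $\red_U\sigma$ being decomposable.

By Proposition~\ref{prop:min} and Lemma~\ref{lem:dec}, with probability at least $1-e^{-m/2}$ over $h$, this conditioning removes mass at most $e^{-m}$. Finally, stop the whole algorithm and return $0$ if it runs for more than $e^{Cm}$ steps. For large $C$, Markov's inequality shows that this changes the output law by $O(e^{-2m})$. The total error is at most $2e^{-m}$. \qed

\section{Sampling and approximate counting in the box}\label{sec:global}

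\begin{proof}[Proof of Theorem~\ref{thm:main}]
List $\Lambda$ as $v_1,\dots,v_N$ in lexicographic order. Let $m=\lceil C_3\log(2N/\delta)\rceil$, where $C_3$ is large in terms of $d,q,\beta,c_0$. Put
\[
\Lambda_i=\{v_1,\dots,v_i\},\qquad V_i=\Lambda_i\cap\Ball(v_i,m^{12}),\qquad V_i'=V_i\setminus\{v_i\}.
\]
These sets are regular and do not depend on $h$. We require that, for every $i$:
\begin{itemize}
\item the conclusion of Proposition~\ref{prop:local} holds for $V_i$;
\item the conclusion of Proposition~\ref{prop:min} holds for $\Lambda_i$, $V_i$ and $V_i'$, with $J=\lceil\log_2n\rceil$ and $u=m^4\ge(J+1)^4$;
\item $|h_{v_i}|\le\sqrt m$.
\end{itemize}
This fails with probability $O(Ne^{-m/2})$. So with probability at least $1-N^{-c_0}$ it holds for all integers $m\ge C_3\log(2N)$, and hence for all $\delta$.

\emph{Sampling.} We add one vertex at a time, starting from the zero coloring. For colorings $\sigma,\sigma'$, let $D$ be the component of $v_i$ in $\{x:\sigma_x\ne\sigma'_x\}$, with $D=\emptyset$ if they agree at $v_i$. Exchanging $\sigma$ and $\sigma'$ on $D$ is an involution that preserves $D$. It also preserves $w(\sigma)w(\sigma')$, because the two colorings agree at every outside neighbor of $D$. On pairs with $|D|\le m^{12}$, it is a bijection between
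\[
\Omega_{\Lambda_{i-1}}\times\Omega_{V_i}\qquad\text{and}\qquad\Omega_{\Lambda_i}\times\Omega_{V'_i}.
\]

Since $D\subset\supp\sigma\cup\supp\sigma'$, Lemma~\ref{lem:sparse} gives $|D|\le C\eta(|D|+m^{12})$ when both colorings are $(\eta,m^4)$-minimal. As $\eta$ is small, this implies $|D|\le m^{12}$. So under either product measure, $|D|>m^{12}$ has probability at most $2e^{-m^4}$. Thus the exchange turns independent samples from $\mu_{\Lambda_{i-1}}$ and $\mu_{V_i}$ into a pair whose first coordinate has law within $4e^{-m^4}$ of $\mu_{\Lambda_i}$.

We draw the samples on $V_i$ by Proposition~\ref{prop:local}. After step $i$, the law of the current coloring is within $3Ne^{-m}\le e^{-m/2}\le\delta$ of $\mu_{\Lambda_i}$. The running time is $N^{O(1)}e^{O(m)}$, which is polynomial in $N$ and $1/\delta$.

\emph{Counting.} We use the standard reduction of \cite{JVV}. We have $Z_\Lambda=\prod_ip_i^{-1}$, where
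\[
p_i=\frac{Z_{\Lambda_{i-1}}}{Z_{\Lambda_i}}=\mu_{\Lambda_i}(\sigma_{v_i}=0)\ge q^{-1}e^{-2d\beta-2\beta\sqrt m}\ge e^{-m/8}.
\]
Run the sampler $\lceil e^{2m}\rceil$ times. By Hoeffding's inequality, with probability at least $3/4$ the empirical frequencies estimate every $p_i$ to within $2e^{-m/2}$. The relative error of each factor is then at most $2e^{-3m/8}\le\delta/(2N)$, so the product is within a factor $e^\delta$ of $Z_\Lambda$.
\end{proof}

\section{Conclusions}

At low temperature and weak disorder, long-range order does not prevent efficient sampling or counting for the random field Potts model in dimension $d\ge3$. The proof uses no correlation inequality. It rests on a match of exponents: the cost in disorder of creating a droplet and the description length of its cross-section are both of order $L^{d-2}$. Several questions remain.

\begin{enumerate}
\item Our constants $\beta_0$ and $\eps_0$ are perturbative. For $q=2$, order is known at every temperature below the critical point of the pure model if the disorder is weak enough \cite{DLX}. Do polynomial-time algorithms exist throughout that range, and in its Potts analogue?
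\item The counting algorithm is randomized because each gluing step is corrected by rejection. Is there a deterministic one?
\item The degree of our polynomial is large and grows with $\beta$. Can it be bounded uniformly in $\beta$?
\end{enumerate}

\appendix
\section{Proof of the bound on $X_\pi$}\label{app}

We prove \eqref{eq:X} using the tail form of Dudley's inequality \cite[Theorem~8.1.6]{Ver}. Let $(X_\pi)$ be a process on a finite metric space of diameter $\Delta$, whose increments have sub-Gaussian norm at most $A$ times the distance. Let $\mathcal N(r)$ be the covering numbers of the space. Then, with probability at least $1-2e^{-u}$,
\[
\sup_{\pi,\pi'}|X_\pi-X_{\pi'}|\le CA\Big(\int_0^\infty\sqrt{\log\mathcal N(r)}\,dr+\Delta\sqrt u\Big).
\]
Our metric is the square root of the Hamming distance.

\emph{Increments.} This step is due to Ding and Zhuang \cite{DZ}, with Gaussian concentration replaced by the martingale argument of \cite{Kon}. Let
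\[
G(h)=\log\sum_{f\in\Omega_V}e^{-\beta H(f)+\beta\sum_{v\in V}h_v(f_v)},\qquad h^\pi_v(a)=h_v(a+\pi_v).
\]
Then $X_\pi-X_{\pi'}=G(h^\pi)-G(h^{\pi'})$. Condition on the field outside $D=\{v:\pi_v\ne\pi'_v\}$. By shift invariance, the two terms have the same conditional law.

Replacing $h_v$ by an independent copy $h'_v$ changes $G$ by at most $\beta(|h_v|+|h'_v|)$. Reveal the fields in $D$ one at a time. By Jensen's inequality and symmetrization, each martingale difference has conditional moment generating function at most
\[
\E\cosh\big(t\beta(|h_v|+|h'_v|)\big)\le e^{Ct^2\beta^2\eps^2}.
\]
So both terms deviate from their common conditional mean by variables of sub-Gaussian norm $O(\beta\eps\sqrt{|D|})$. We may therefore take $A=C\beta\eps$.

\emph{Covering numbers.} Consider the $\pi\in\Omega_V$ with $\|\partial\pi\|\le z$. They satisfy $H(\pi)\lesssim z$. Following \cite{Ch,FFS}, for $k\le J$ let $\pi_k$ take on each $k$-cube a most frequent value of $\pi$. By \eqref{eq:iso}, $\pi$ and $\pi_k$ differ at no more than $2^{k+1}H_Q(\pi)$ vertices of each $k$-cube $Q$. So they differ at $O(2^kz)$ vertices in total.

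Let $\cQ$ be the family of $k$-cubes that have a neighboring $k$-cube with a different value of $\pi_k$. The function $\pi_k$ is determined by $\cQ$ and its values there. By \eqref{eq:iso}, a cube of side $2^{k+1}$ containing two such neighbors contains $\Omega(2^{k(d-1)})$ bichromatic edges of $\pi$. Since $d\ge3$, we get $|\cQ|\lesssim z4^{-k}$. We also get $\nu_j(\bigcup\cQ)\lesssim\nu_j(\partial\pi)$ for $j\ge k$. Therefore
\[
\sum_{j=k}^J\nu_j\big(\textstyle\bigcup\cQ\big)\lesssim z\displaystyle\sum_{j\ge0}\min\big(4^{-k},(j+1)^{-4}\big)\lesssim z2^{-3k/2}.
\]
By \eqref{eq:forest}, $\log\mathcal N(C\sqrt{2^kz})\lesssim z2^{-3k/2}$. The class has at most $e^{Cz}$ elements. Its diameter is $O(\sqrt{2^Jz})$, because $|\supp\pi|\le2^JH(\pi)$. Hence the entropy integral of the class, and of any subclass, is at most
\[
Cz+C\sum_{k\le J}\sqrt{2^kz}\,\sqrt{z2^{-3k/2}}\lesssim z .
\]

\emph{Conclusion.} For integers $i,i'\ge0$, apply Dudley's inequality to the class with $\|\partial\pi\|\le2^i$ and $|\supp\pi|\le2^{i'}$, replacing $u$ by $u+2+i+i'$. Each class contains $0$, and $X_0=0$. The failure probabilities sum to at most $e^{-u}$. For $\pi\ne0$, use the least admissible $i$ and $i'$. Then $2^{i'}\lesssim2^{3i/2}$ by \eqref{eq:iso}, so $\sqrt{2^{i'}(2+i+i')}\lesssim2^i$. We obtain
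\[
|X_\pi|\lesssim\beta\eps\big(\|\partial\pi\|+\sqrt{u|\supp\pi|}\big),
\]
which gives \eqref{eq:X} when $\eps$ is small in terms of $\eta$. \qed

\end{document}
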